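# Mapping class groups as fundamental groups of $A$-discriminant complements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the fundamental group of the space of smooth complete intersection curves of large multidegree in $\mathbf P^n$, for $n\ge 3$. This space is the complement of an $A$-discriminant. Its fundamental group has a presentation by admissible curves, and is a central extension of an $r$-spin mapping class group. The proof combines linkage with a Zariski–Lefschetz induction.

## 1. Introduction

The monodromy of an $A$-hypergeometric system represents the fundamental group of the complement of a union of $A$-discriminants. Forsgård and Matusevich [FM] compare these groups for different collections $A$, and identify our ignorance of the groups themselves as the obstacle to further progress. For a single discriminant, computing the group is a problem of Dolgachev and Libgober [DL], who proposed to study its action on the varieties being parametrized.

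For divisors on curves this action is faithful, and one obtains subgroups of surface braid groups [DL, Sh]. There are also descriptions for hyperelliptic and trigonal linear systems [Sa2, BL]. For projective hypersurfaces Lönne [Lö] found a presentation, but the monodromy has a large kernel, both on homology [CT] and, for plane curves, in the mapping class group [Sa1]. For complete intersection curves, Banerjee and Salter [BS] computed the *image* of the monodromy. We compute the group itself, and find that the large kernel disappears in codimension at least two.

Fix $n\ge3$ and degrees $d_1,\dots,d_{n-1}$, and let $A$ be the Cayley configuration of the monomials of these degrees. Then $\mathbf C^A=\bigoplus_i H^0(\mathbf P^n,\mathcal O(d_i))$, and the $A$-discriminant $\Delta$ consists of the systems $f$ whose zero scheme $Z(f)$ is not a smooth curve [GKZ, Ch. 9]. Put
$$G=\pi_1(\mathbf C^A\setminus\Delta),$$
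and let $\rho\colon G\to\operatorname{Mod}(\Sigma)$ be the monodromy on a smooth member $\Sigma$.

Set $r=\sum d_i-n-1$. By adjunction, $\Sigma$ carries a $1$-form whose divisor is $r$ times a hyperplane section. Winding numbers modulo $r$ with respect to this form define an $r$-spin structure $\phi$. A simple closed curve $c$ is *admissible* if it is nonseparating and $\phi(c)=0$. Each meridian of $\Delta$ acts as the Dehn twist $T_c$ about an admissible curve, its vanishing cycle.

**Theorem 1.1.** *For each $n\geq3$ there is a constant $d_0$ such that the following holds if all $d_i\ge d_0$. Every isotopy class of admissible curves $c\subset\Sigma$ is the vanishing cycle of exactly one meridian $t_c\in G$, and*
$$G=\big\langle\, t_c,\ c\text{ admissible}\ \big|\ t_b\,t_c\,t_b^{-1}=t_{T_b(c)}\,\big\rangle .$$

Let $\operatorname{Mod}(\Sigma)[\phi]$ be the stabilizer of $\phi$, a subgroup of finite index.

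**Theorem 1.2.** *Under the same assumptions there is an exact sequence*
$$1\to K\to G\xrightarrow{\ \rho\ }\operatorname{Mod}(\Sigma)[\phi]\to1,$$
*where $K$ is the center of $G$. It is finitely generated of rank two.*

In particular, $G$ has solvable word problem, and the projective monodromy of every irreducible local system on $\mathbf C^A\setminus\Delta$ factors through $\operatorname{Mod}(\Sigma)[\phi]$.

Both theorems fail for $n=2$, by [Sa1]. We do not compute $d_0$. The theorems concern the $A$-discriminant alone, and the proof requires that the other factors of the principal $A$-determinant are not removed (Remark 4.5).

**Outline.** Section 2 collects background. Section 3 shows how to glue homomorphisms out of framed mapping class groups. In Section 4 we prove that the monodromy kernel of a fixed singularity becomes central in $G$. Section 5 extends this to a singularity that carries all the genus of $\Sigma$. We prove the main theorems in Section 6, and apply them to sparse systems in Section 7.

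## 2. Preliminaries

A *meridian* of a hypersurface follows a path to a smooth point, circles the hypersurface positively, and returns. The meridians of an irreducible hypersurface are conjugate. We use three standard theorems.

**(Z)** [Di, Ch. 4]. The fundamental group of an affine hypersurface complement has a finite presentation whose generators are meridians and whose relations have the form $w\tau w^{-1}=\tau'$. For a projective hypersurface complement, a general line induces a surjection on $\pi_1$, and a plane transverse to all strata induces an isomorphism.

**(N)** [No, Lem. 1.5]. Let $Y'\to Y$ be a smooth morphism of smooth connected varieties with connected general fiber $F$. If its image omits only a set of codimension at least two, then $\pi_1F\to\pi_1Y'\to\pi_1Y\to1$ is exact.

**(L)** [GM, Part II; HL]. Let $\Delta\subset(\mathbf C^k,0)$ be a hypersurface germ, $S$ a small sphere, and $\Omega$ a thin neighborhood in $S$ of an arbitrary linear subspace $Z$. Then $\pi_1(\Omega\setminus\Delta)\to\pi_1(S\setminus\Delta)$ is surjective if $\dim Z\ge2$, and bijective if $\dim Z\ge3$.

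A *framed surface* is a compact connected oriented surface $S$ with boundary, equipped with a nowhere vanishing vector field. Let $\Gamma(S)\subset\operatorname{Mod}(S)$ be the stabilizer of this field up to homotopy relative to $\partial S$. A curve in $S$ is *admissible* if it is nonseparating and has winding number zero. The twist $T_c$ changes the winding number of an arc or curve $x$ by $\langle x,c\rangle$ times that of $c$. If $S'$ arises from $S$ by attaching $1$-handles, then $\Gamma(S)=\Gamma(S')\cap\operatorname{Mod}(S)$, because $H_1(S)\to H_1(S')$ is injective.

We need two facts from [CS, Prop. 2.15 and §5]. In genus at least two, any two boundary points are joined by a nonseparating arc of any prescribed winding number. In genus at least five, $\Gamma(S)$ is generated by admissible twists.

**Lemma 2.1.** *Suppose that a mapping class carries one system of disjoint arcs or curves in $S$ to another, preserving their winding numbers. If the complement is connected and has genus at least two, then the systems lie in one $\Gamma(S)$-orbit.*

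*Proof.* Pulling back, we get two framings which agree near the boundary and near the first system, and which have the same generalized Arf invariant. By [RW1, Thm. 2.9], the framings of the complement relative to its boundary form two orbits, distinguished by that invariant. Passing from one orbit to the other also changes the invariant on $S$. Hence our two framings lie in the same orbit. ∎

A *singularity* will mean an isolated complete intersection curve germ $X\subset\mathbf C^n$. Its *local group* $L_X$ is the fundamental group of the discriminant complement in a versal base. The residue form frames the Milnor fiber $F_X$, so we have a monodromy homomorphism
$$\rho_X\colon L_X\to\Gamma(F_X),\qquad N_X:=\ker\rho_X .$$
It is surjective for plane curve singularities of genus at least five which are not of type $A$ or $D$ [PS, Thm. A].

If a nearby fiber has singularities $X_1,\dots,X_k$, openness of versality gives a homomorphism $\prod L_{X_j}\to L_X$, compatible with the inclusions of Milnor fibers. Along a connected family in which the $X_j$ keep their analytic types, the discriminant is locally a product, and this homomorphism is constant up to conjugation. Similarly, if the degrees are large in terms of $X$, the systems in $\mathbf C^A$ whose only singularity is $X$ form a connected set, along which $\mathbf C^A$ is versal. This defines $L_X\to G$.

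## 3. Framed surfaces

In this section, *large genus* means genus exceeding a suitable absolute constant.

Fix $b_0,b_1\in\partial S$. A simplex of the *disordered arc complex* $\mathcal D$ is a system of arcs from $b_0$ to $b_1$, with disjoint interiors and connected complement, whose anticlockwise orders at $b_0$ and $b_1$ agree. This complex is simply connected in genus at least four [HVW, Thm. C]. Let $\mathcal E\subset\mathcal D$ be the full subcomplex of arcs with a given winding number.

**Lemma 3.1.** *If $S$ has large genus, then $\mathcal E$ is connected and simply connected.*

*Proof.* The arcs that can follow a simplex $\sigma\in\mathcal D$ form the disordered complex of the cut surface, as do those that can precede it. Let $\mathcal E^\sigma$ be the part of $\mathcal E$ that can follow $\sigma$. It is a complex of the same kind as $\mathcal E$, and is nonempty if the cut surface has genus at least two.

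If $\sigma$ has five arcs, then its neighborhood has genus two. The neighborhood therefore contains a nonseparating arc with the given winding number, and this arc cones off $\mathcal E^\sigma$ in $\mathcal E$.

Given vertices $u,u'\in\mathcal E$, choose a path $a_0,\dots,a_k$ in $\mathcal D$ with $u\in\mathcal E^{a_0}$ and $u'\in\mathcal E^{a_k}$. Pick a vertex in each $\mathcal E^{\{a_{i-1},a_i\}}$. This joins $u$ to $u'$ by a sequence in which consecutive terms lie in a common $\mathcal E^a$. Repeat the argument inside each $\mathcal E^a$. After five rounds, consecutive terms lie in a common cone. Thus $\mathcal E$ is connected in large genus.

Next, consider a covering of $\mathcal E$ that is trivial over every $\mathcal E^a$. The complexes $\mathcal E^\sigma$ with $\dim\sigma\le2$ are connected, so the sets of sections over them form a local system on $\mathcal D$. This local system is constant. Compatible sections over the $\mathcal E^a$ agree at each vertex $u$, because the arcs preceding $u$ form a connected complex. Since every edge of $\mathcal E$ lies in some $\mathcal E^a$, the covering is trivial.

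The universal covering is trivial over $\mathcal E^\sigma$ when $\sigma$ has five arcs. Applying the last paragraph five times, we find that it is trivial over $\mathcal E$. ∎

The first assertion below is a case of the stabilization lemma of [CS]. We also need the relations.

**Proposition 3.2.** *Let $S$ have large genus, and let $S'$ be obtained by attaching one handle. Let $c\subset S'$ be an admissible curve that runs once over the handle, such that $a=c\cap S$ is nonseparating in $S$. Then $\Gamma(S')$ is generated by $\Gamma(S)$ and $T_c$.*

*Choose an admissible curve $b\subset S$ crossing $a$ once, with $S\setminus(a\cup b)$ connected. A homomorphism $\lambda\colon\Gamma(S)\to Q$ extends to $\Gamma(S')$ with $T_c\mapsto t$, provided that $t$ commutes with $\lambda(\Gamma(S\setminus a))$ and satisfies the braid relation with $\lambda(T_b)$.*

*Proof.* Let $e$ be the cocore of the handle, and form the complex $\mathcal E$ of $S'$ containing $e$. By Lemma 2.1, $\Gamma(S')$ is transitive on its vertices, edges and triangles. The action preserves the ordering of each simplex. Representatives are
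$$e,\qquad (e,T_ce),\qquad (e,T_ce,T_bT_ce).$$
The vertex has stabilizer $\Gamma(S)$. The edge has stabilizer $\Gamma(S\setminus a)$, which commutes with $T_c$. The three sides of the triangle are the translates of this edge by $1$, $T_b$ and $T_cT_b$, so the triangle contributes the relation $T_cT_bT_c=T_bT_cT_b$. The claim is now Brown's presentation [Br] for an action on a simply connected complex. ∎

**Proposition 3.3.** *Let $S$ be obtained from a surface $S_0$ of large genus by attaching two disjoint families of handles, and let $S_i$ be the union of $S_0$ with the $i$th family. Let $R_1\subset S_1$ and $R_2\subset S_2$ be disjoint, possibly disconnected, subsurfaces. Assume that each handle in the $i$th family lies in $R_i$, and has both feet on one component of $R_i\cap S_0$, of genus at least two.*

*Let $\lambda_i\colon\Gamma(S_i)\to Q$ be homomorphisms which agree on $\Gamma(S_0)$. If $\lambda_1(T_c)$ and $\lambda_2(T_{c'})$ commute for all admissible $c\subset R_1$ and $c'\subset R_2$, then they have a common extension to $\Gamma(S)$.*

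*Proof.* Close up the core of each handle $h$ of the $i$th family to an admissible curve $c_h$, using a nonseparating arc $a_h\subset R_i\cap S_0$. Set $t_h=\lambda_i(T_{c_h})$. We extend $\lambda_1$ over the handles of the second family, one at a time, by $T_{c_h}\mapsto t_h$.

Suppose that a set $J$ of these handles has been added, and let $h$ be the next one. By the first part of Proposition 3.2, the extension so far agrees with $\lambda_2$ on $\Gamma(S_0\cup J)$. Also, $\Gamma((S_1\cup J)\setminus a_h)$ is generated by $\Gamma((S_0\cup J)\setminus a_h)$ and the twists $T_{c_{h'}}$ for $h'$ in the first family. Here each $a_{h'}$ remains nonseparating, since it has a dual curve in $R_1$.

The element $t_h$ commutes with the image of the first group because $\lambda_2$ is a homomorphism, and with the $t_{h'}$ by assumption. Choosing $b\subset S_0$, the braid relation also follows from $\lambda_2$. Hence Proposition 3.2 applies. ∎

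## 4. Linkage

**Proposition 4.1.** *Let $X$ be a singularity. If all $d_i$ are sufficiently large in terms of $X$, then $N_X$ maps into the center of $G$.*

We place $X$ on a curve that can move freely in moduli, and link this curve to a residual curve in the sense of Peskine and Szpiro [PSz]. Reducible complete intersections are also the main tool in [BS]. We begin with a punctured version of a theorem from [DL, Sh].

**Lemma 4.2.** *Let $C$ be a smooth curve of genus $h$, let $H\subset C$ be finite, and let $\Lambda$ be a line bundle of degree $N\ge2h+5$. The fundamental group of the space of reduced divisors in $|\Lambda|$ that avoid $H$ injects into the braid group of $C\setminus H$.*

*Proof.* The map $\operatorname{Sym}^NC\to\operatorname{Pic}^NC$ is a projective bundle. The strata of codimension at most three in the excluded hypersurface are defined by containing divisors of degree at most six, which impose independent conditions. So every fiber is transverse to the strata of codimension at most two, and meets the rest in codimension at least three.

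Over a small ball $B\subset\operatorname{Pic}^NC$ we can therefore choose a family of transverse planes. Their complements form a trivial bundle, and by (Z) each has the same fundamental group as the fiber containing it. It follows that the universal covers of the fibers fit together to a covering space over $B$. Likewise, a covering that is trivial on the planes is trivial. Thus each fiber has the same fundamental group as the preimage of $B$.

Now pull back to the contractible universal cover of $\operatorname{Pic}^NC$. By van Kampen's theorem, the total space has the fundamental group of a fiber. This total space is a covering of the configuration space of $C\setminus H$. ∎

Consider a smooth connected variety $\overline Y$ with a smooth connected divisor $\partial Y$, and put $Y=\overline Y\setminus\partial Y$. A meridian $\tau$ determines a *peripheral subgroup* $P(Y)\subset\pi_1Y$, the image of the fundamental group of a punctured tubular neighborhood of $\partial Y$. It centralizes $\tau$.

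Let $\overline Y'$ be open in a vector bundle over $\overline Y$, and let $\partial Y'\neq\emptyset$ be the preimage of $\partial Y$. Assume that $Y'\to Y$ is onto up to codimension two. We call this map *good* if the fundamental group of its general fiber maps into $P(Y')$. That image is normal by (N), so the condition can be tested near any point of $\partial Y'$.

**Lemma 4.3.** *If $Y'\to Y$ is good, then $P(Y')$ is the full preimage of $P(Y)$. The map is good if the removed set is conical and, in some fiber over $\partial Y$, there is a pencil meeting it only transversally, at points where it is a smooth hypersurface.*

*Proof.* The first claim follows from (N), since $P(Y')\to P(Y)$ is onto. For the second, the punctured pencil extends to a trivial family across $\partial Y$. So the loops in a nearby general pencil are peripheral, as is the scalar loop. They generate by (Z). ∎

**Lemma 4.4.** *If all $d_i$ are sufficiently large in terms of $X$, then the images of $N_X$ and $L_X$ in $G$ commute.*

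*Proof.* Choose an integral projective curve $C_0$, of arithmetic genus $h\ge2$, whose only singularity is $X$. Fix integers $h\ll e\ll m\ll M$, and set $r'=M+(n-2)m-n-1$. All vanishing and jet separation statements below follow from these choices and from the boundedness of integral curves of degree $e$.

Let $\overline Y_0$ parametrize triples $(C,H,D)$, where

- $C$ is integral of arithmetic genus $h$, and is smooth or has one node;
- $H$ is an ordered set of $e$ smooth points;
- $D\in|r'H-K_C|$ consists of distinct smooth points outside $H$.

Let $\partial Y_0$ be the nodal locus. Apply (N) to $Y_0\to\mathcal M_{h,e}$. By Lemma 4.2 and the Birman exact sequence,
$$\pi_1Y_0\longrightarrow\operatorname{Mod}(C,H\cup D)\quad\text{is injective.}\tag{4.1}$$
We build a tower of good maps over $Y_0$.

*Step 1: the embedding.* Obtain $\overline Y_1$ by choosing $s\in H^0(C,\mathcal O(H))^n$ such that $(1:s)$ embeds $C$ in $\mathbf P^n$. In each fiber, the choices that identify two smooth points outside $H$ have codimension $n-2\geq1$. All other failures, including two such identifications, have codimension at least two. When $n=3$, the smooth incidence variety of identified pairs therefore maps birationally onto the removed hypersurface, also in a nodal fiber. So a general pencil there satisfies Lemma 4.3. When $n>3$, a general pencil misses the removed set.

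*Step 2: all equations but one.* The conormal sheaf $I_C/I_C^2$ is locally free of rank $n-1$. Obtain $\overline Y_2$ by choosing
$$f'=(f_2,\dots,f_{n-1})\in H^0(I_C(m))^{n-2}$$
with everywhere independent images in this sheaf. Dependence at a given point, including the node, has codimension two. So does dependence at two variable points. Lemma 4.3 applies as in Step 1.

*Step 3: the last equation.* Let $E$ be the space of $f_1\in H^0(I_C(M))$ for which
$$df_1\wedge\dots\wedge df_{n-1}\in H^0(C,\mathcal O(r'H-K_C))$$
vanishes on $D$. This determinant is a scalar $\varepsilon(f_1)$ times a fixed section. The functional $\varepsilon$ is nonzero, since $H^1(I_C^2(M))=H^1(\mathcal O_C(M-m))=0$. So the spaces $E$ form a vector bundle over $\overline Y_2$.

If $\varepsilon(f_1)\ne0$, then $Z(f)$ coincides with $C$ near $C\setminus D$, and has a node at each point of $D$. Let $\overline Y_3$ be the open set where $\varepsilon\ne0$ and $Z(f)$ is smooth off $C$ and transverse to the hyperplane at infinity. Outside codimension two in $Y_2$, the surface $W=Z(f')$ and its curve at infinity have finitely many singular points. There the fiber is nonempty, by Bertini's theorem.

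We test goodness near a special point $y_0\in\partial Y_2$. At the node $o\in C$, choose coordinates with $I_C=(uv,z_1,\dots,z_{n-2})$. Take $f'$ general among the systems having, to high order, the form
$$(uv+z_1^2+\beta z_1,\ z_2,\dots,z_{n-2})\tag{4.2}$$
with $\beta=0$. Then $W$ is smooth except for an ordinary double point at $o$, and is transverse to infinity.

For $y$ near $y_0$, choose general $g,k\in E_y$, depending holomorphically on $y$, with $\varepsilon(g)=0$ and $\varepsilon(k)=1$. Consider the pencil $g+\varepsilon k$. Outside a small disc $|\varepsilon|<\varepsilon_0$, its bad members at $y_0$ have one extra node or one simple tangency at infinity, and they are met transversally. As in Lemma 4.3, the loops in this part of a nearby pencil are peripheral.

It remains to treat the small disc. On $W$, the divisor of $g$ is $2C+C''$. Here $C''$ is smooth, transverse to $C$ and to infinity, and disjoint from $D\cup H\cup\{o\}$. Near a point of $C\cap C''$, the curve residual to $C$ in $Z(g+\varepsilon k,f')$ is the standard smoothing of the node of $C+C''$. Hence a member with small $\varepsilon\neq0$ can be bad only near $o$.

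Near $o$, the function $k$ is an equation for $C$ in $W$, and $g=k^2w$ on $W$ for a unit $w$. The residual curve is $\{kw=-\varepsilon\}$. These curves form a deformation of the node. Its smoothing parameter has the form
$$t(y)+\varepsilon\,b(y,\varepsilon),$$
where $t$ is a local equation for $\partial Y_2$. As $W$ is singular at $y_0$, we have $b(y_0,0)=0$. Varying $\beta$ in (4.2) fixes $t$ and changes $b$ to first order. So $(\varepsilon,t,b)$ is part of a coordinate system, in which the good members are given by
$$\varepsilon\,t\,(t+\varepsilon b)\ne0 .$$

This complement is weighted homogeneous, and the functions $(\varepsilon,t,t+\varepsilon b)$ identify it with $(\mathbf C^*)^3$. Its local fundamental group is thus $\mathbf Z^3$. In the region $|t|\ll|\varepsilon b|$, the circles in $t$, $\varepsilon$ and $b$ have classes $(0,1,0)$, $(1,0,1)$ and $(0,0,1)$. They are peripheral, and they generate. Hence all loops in the pencil are peripheral, and $Y_3\to Y_2$ is good.

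*Step 4: smoothing $D$.* Let $\overline Y_4\to\overline Y_3$ be the bundle of nonzero smoothing parameters of the nodes in $D$. It is locally trivial across the boundary, and therefore good. In the sequence
$$0\to \mathcal N_C\to\mathcal O_C(M)\oplus\mathcal O_C(m)^{n-2}\to\bigoplus_{p\in D}T^1_p\to0$$
we have $H^1(\mathcal N_C)=0$, since $\mathcal O_C(1)$ is nonspecial. Thus systems of multidegree $(M,m,\dots,m)$ smooth these nodes independently of each other and of the deformations of $C$.

Let $\overline U$ be the space of such systems that are transverse to infinity and are smooth or have one node, with $\partial U$ the nodal locus. Over any compact set, smoothing $D$ maps $\overline Y_4$ to $\overline U$, transversally to the boundary. It carries $P(Y_4)$ into $P(U)$.

*Step 5: raising the degrees.* Assume that all $d_i>M$, and use affine coordinates. Let $\overline Y_5\to\overline U$ consist of the pairs $(f,g)$ with the following properties. The terms of $g_i$ have degrees in $(\deg f_i,d_i]$, and the system $f^{\rm top}+g\in\mathbf C^A$ is singular only at the origin, where $f^{\rm top}$ denotes the leading forms. The fibers are nonempty by Bertini's theorem. They depend only on $f^{\rm top}$, and a nodal system can have general leading forms. So this map is good. Over any compact set, the formula
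$$\delta^{\deg f_i}f_i(x/\delta)+g_i(x),\qquad 0<\delta\ll1,$$
maps $Y_5$ to $\mathbf C^A\setminus\Delta$.

*Conclusion.* The choices of $H,D,s,f',f_1$ can also be made on $C_0$, whose embedding dimension is at most $n$. Each is an open condition in a smooth family. So the deformation space of $(C_0,H,D,s,f)$ is smooth over that of $C_0$, and hence over the versal base of $X$. We obtain compatible homomorphisms from $L_X$ to all the groups above. Their composite to $G$ is the homomorphism of Section 2, because smoothing $D$ and adding terms of high order at $X$ preserve its analytic type.

Let $\gamma\in N_X$, and let $\tau\in L_X$ be a meridian. By (4.1), $\gamma$ is trivial in $\pi_1Y_0$. By Lemma 4.3, it lies in the peripheral subgroup determined by $\tau$ at every stage of the tower. So it commutes with $\tau$ in $G$. The meridians generate $L_X$. ∎

**Remark 4.5.** Step 1 uses $n\ge3$, and Step 3 uses a singular surface $W$. The principal $A$-determinant vanishes when $W$ is singular. On its complement, the cyclic covers of $W$ branched along the curve form smooth families, as in the construction of Carlson and Toledo [CT].

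*Proof of Proposition 4.1.* Fix $k$ much larger than the determinacy order of $X$, and let $X'$ be the singularity $x_1^k=\dots=x_n^k$. Choose general $f,g\in\mathbf C^A$ having, to high order, the equations of $X$ and $X'$ at the origin. Every $f+sg$ with $s\in\mathbf C$ has the singularity $X$ there. It is smooth elsewhere, except for finitely many values of $s$ at which a node appears transversally.

Apply (Z) to a general line near this pencil. It shows that $G$ is generated by the central scalar loop, the image of $L_{X'}$, and the loops in a thin neighborhood of a large disc $|s|\le R$. The complement of $\Delta$ in that neighborhood is homotopy equivalent to a product, with fundamental group $L_X\times\pi_1(\text{punctured disc})$.

An element of $N_X$ commutes with the second factor. For large $s$, the first factor maps into $L_{X'}$, and $N_X$ maps into $N_{X'}$. Lemma 4.4, applied to $X'$, gives the remaining commutations. ∎

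## 5. Binomial singularities

Write $z=x_n$. Let $\mathcal P\subset\mathbf C^A$ consist of the systems
$$p_i(x_i)-q_i(z),\qquad i=1,\dots,n-1,$$
with $p_i,q_i$ monic of degree $d_i$. At a point where $p_i$ and $q_i$ vanish to orders $a_i$ and $b_i$, the curve has the *binomial singularity* $x_i^{a_i}=z^{b_i}$. We call the $a_i$ and $b_i$ its exponents. Fix $m_0$ so that $x^{m_0}=z^{m_0}$ has large genus.

**Lemma 5.1.** *If $X$ is binomial with all exponents at least $m_0$, then $\rho_X$ is surjective.*

*Proof.* Realize $F_X$ as $x_i^{a_i}=q_i(z)$, where $\deg q_i=b_i$ and all roots are distinct. It is a thickening of the preimage of a star joining a base point to these roots. The preimages of the base point, or *sheets*, form the grid $\prod_i\{0,\dots,a_i-1\}$. For each root of $q_i$ and each grid line in direction $i$, there is one further vertex, joined to all sheets on that line. The cyclic order of the roots is the same at every sheet.

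Colliding two roots along the star produces singularities $x_i^{a_i}=z^2$ or $x_i^{a_i}=x_j^{a_j}$. Pham's description [Ph] gives the following vanishing cycles:

- a $4$-cycle for each grid edge in direction $i$ and two roots of $q_i$;
- an $8$-cycle for each grid square in directions $i,j$, using the first roots of $q_i$ and $q_j$.

An $8$-cycle has intersection number $\pm1$ with any $4$-cycle through the first root over one of its sides. Indeed, they share a path of length two and leave it on opposite sides.

Start with the line through $0$ in direction $1$, with all roots of $q_1$. This is the Milnor fiber of $x_1^{a_1}=z^{b_1}$, whose framed mapping class group lies in the image by [PS]. Build the grid one direction at a time, layer by layer, taking the sheets in each layer in lexicographic order. For each new edge in a layer, attach the $8$-cycle of the square below it. Then attach, over the grid edges just created, the $4$-cycles joining the first root to the other roots.

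The edges of each grid line are added in increasing order, so each cycle meets the preceding graph in a single path. That path is nonseparating, since the cycle has intersection number $\pm1$ with an earlier one. Proposition 3.2 applies at every step. ∎

**Proposition 5.2.** *Let $X$ be a binomial singularity of a member of $\mathcal P$, with all exponents at least $m_0$. Then $N_X$ is normally generated in $L_X$ by images of groups $N_{X'}$, where $X'$ is a binomial singularity of a nearby member of $\mathcal P$ with all exponents in $[m_0,2m_0+2]$.*

*Proof.* We use induction on the sum of the exponents. Suppose that some exponent $a$ exceeds $2m_0+2$. We may assume that it is $a_1$ or $b_1$. Let $t$ be the corresponding variable $x_1$ or $z$, centered at the singular point.

Replace the factor $t^a$ of $p_1$ or $q_1$ by a nearby monic polynomial $u(t)$. These deformations form a linear subspace $Z$ of a versal base. The projection of the deformed curve to the $t$-line is finite, and is unramified away from $0$ and the roots of $u$. The types of its singularities depend only on the multiplicities of the roots and on the order of $u$ at $0$.

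Choose $u_0$ with simple roots $\xi_1,\dots,\xi_a$, placed in this order on a line missing $0$. Realize $F_X$ as a very small smoothing of the corresponding curve. For an interval $I\subset[1,a]$, let $R_I$ be the preimage of a thin neighborhood of the segment spanned by the $\xi_j$ with $j\in I$. Define $S_I$ in the same way, using the triangle spanned by this segment and $0$.

Collapsing the triangle produces a binomial singularity with Milnor fiber $S_I$, in which $|I|$ replaces $a$. Let $L_I\subset L_X$ be the image of its local group. Collapsing the segment produces singularities whose Milnor fibers are the components of $R_I$. They are binomial if $t=x_1$, and of the form $x_1^{a_1}=z^{|I|}$ if $t=z$. Let $L_I^\flat$ be generated by their local groups.

Performing collapses successively shows that $L_J,L_J^\flat\subset L_I$ for $J\subset I$. Performing them simultaneously shows that $L_I^\flat$ and $L_J^\flat$ commute for disjoint $I,J$. Put $I_1=[1,a-1]$ and $I_2=[2,a]$. We claim that
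$$L_X=\langle L_{I_1},L_{I_2}\rangle.\tag{5.1}$$

Let $Z^\circ\subset Z$ be the set where the roots are simple and nonzero. Away from the origin, a general two-dimensional subspace of $Z$ leaves $Z^\circ$ only at polynomials with one double root or with a simple root at $0$. By (L), $L_X$ is generated by loops near $Z^\circ$ and by the local groups at such polynomials.

Up to conjugation by loops near $Z^\circ$, these local groups arise from collapsing a segment $[\xi_j,\xi_{j+1}]$ or $[0,\xi_1]$. Each of their factors lies in $L_{I_1}$ or $L_{I_2}$. The local groups at these collapses contain the local group at $u_0$. They also contain lifts of the standard generators of the annular braid group $\pi_1Z^\circ$. So they generate all loops near $Z^\circ$, which proves (5.1).

Let $Q$ be the quotient of $L_X$ by the normal subgroup in the statement. By induction and Lemma 5.1, the maps $L_{I_i}\to Q$ descend to homomorphisms $\lambda_i\colon\Gamma(S_{I_i})\to Q$. They agree on $\Gamma(S_{I_1\cap I_2})$, again by Lemma 5.1.

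Take $R_1=R_{[1,m_0+1]}$ and $R_2=R_{[a-m_0,a]}$. The branch points near $\xi_1$ and $\xi_a$ attach two families of handles to $S_{I_1\cap I_2}$, as required in Proposition 3.3. By Lemma 5.1 or [PS], admissible twists in $R_1$ and $R_2$ lift to the corresponding groups $L^\flat$, and these commute. Hence $\lambda_1$ and $\lambda_2$ extend to $\lambda\colon\Gamma(F_X)\to Q$. By (5.1), $\lambda\rho_X$ is the quotient map $L_X\to Q$, which therefore kills $N_X$. ∎

## 6. Monodromy

Let $f^0=(x_i^{d_i}-z^{d_i})_i$. The curve $Z(f^0)$ is a union of lines through the origin. Let $L$, $N$ and $F$ be the local group, monodromy kernel and Milnor fiber of its singularity. The surface $\Sigma$ is obtained from $F$ by adding one disc for each point at infinity. The family $\mathbf C^A$ is not versal at $f^0$, so we need one more Zariski theorem.

**Lemma 6.1.** *The local fundamental group of $\mathbf C^A\setminus\Delta$ at $f^0$ is isomorphic to $L$. For large degrees, the resulting map $\pi\colon L\to G$ sends $N$ into the center.*

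*Proof.* Outside codimension three in $\mathbf C^A$, a singular member has one node, two nodes or one cusp, and $\mathbf C^A$ is versal there. So a general three-dimensional affine subspace through $f^0$ is transverse to all strata away from $f^0$. This holds both in $\mathbf C^A$ and in a versal family containing $\mathbf C^A$. Apply (L) in both spaces to obtain the isomorphism.

The singularities $X'$ of Proposition 5.2 belong to finitely many types, depending only on $n$. Each occurs on a member of $\mathbf C^A$ near $f^0$. A general small perturbation vanishing to high order at $X'$ removes all other singularities. Now apply Proposition 4.1. ∎

Let $\widehat G$ be the fundamental group of the space of smooth members transverse to infinity. It surjects onto $G$, and acts on $\Sigma$ with its points at infinity marked.

**Lemma 6.2.** *For each admissible $c\subset F$, the meridians of $\Delta$ in $\widehat G$ with vanishing cycle $c$ exist and all have the same image $t_c\in G$.*

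*Proof.* A nearby $A_4$ singularity gives meridians $\tau_1,\dots,\tau_4\in L$ satisfying the relations of the braid group, with a chain of vanishing cycles $c_1,\dots,c_4$. Existence follows by conjugating $\tau_1$, using Lemmas 2.1 and 5.1.

Apply (N) to the map that sends a system to its leading forms. Rescaling contracts the loops in a general fiber into a neighborhood of $f^0$, so the kernel on fundamental groups lies in the image of $L$. The centralizer of $\tau_1$ surjects onto the fundamental group of the base, since every loop of leading forms lifts to the nodal locus. Thus every meridian of $\Delta$ in $\widehat G$ is a conjugate of $\tau_1$ by an element of $L$.

It remains to show that $\pi(x)$ commutes with $\pi(\tau_1)$ whenever $x\in L$ fixes $c_1$. By Lemma 6.1, it suffices to check this for one lift of each generator of the stabilizer of $c_1$ in $\Gamma(F)$.

This stabilizer is generated by $\Gamma(F\setminus c_1)$ and $\iota=(T_{c_1}T_{c_2})^3$. Indeed, $\iota$ reverses $c_1$. An element preserving its orientation changes the framing of $F\setminus c_1$ by an element of the cyclic group $\ker(H_1(F\setminus c_1)\to H_1F)$. The twist $\iota^2$ about the boundary of a neighborhood of $c_1\cup c_2$ realizes a generator, since that curve has winding number $\pm1$.

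The lift $(\tau_1\tau_2)^3$ of $\iota$ commutes with $\tau_1$. The group $\Gamma(F\setminus c_1)$ is generated by admissible twists $T_{c'}$. By Lemma 2.1, some $y\in L$ carries $(c_1,c_3)$ to $(c_1,c')$. Then the lift $y\tau_3y^{-1}$ of $T_{c'}$ commutes with $y\tau_1y^{-1}\in\tau_1N$, and $\pi(N)$ is central. ∎

A braid of the marked points of $\Sigma$ is *simple* if the sum of its strands vanishes in $H_1(\Sigma)$. Simple braids are generated by half twists, since killing these gives $\pi_1$ of the symmetric product, which is $H_1(\Sigma)$.

**Lemma 6.3.** *If $\beta$ is a simple braid, then $t_{\beta(c)}=t_c$ for all admissible $c\subset F$.*

*Proof.* Let $\mathcal B$ be the group of mapping classes $\beta$ of the marked surface that permute the admissible curves and satisfy $t_{\beta(c)}=t_c$. It is normalized by $\Gamma(F)$.

A loop of hyperplanes transverse to a fixed smooth curve lifts to a loop in $\mathrm{GL}_{n+1}$. It thereby defines an element of $\widehat G$ with central image in $G$, so its braid lies in $\mathcal B$. Circling a simple tangent hyperplane gives a half twist. The associated transpositions act transitively on the marked points, and hence generate the symmetric group. Thus any two marked points $p,q$ are joined by an arc whose half twist lies in $\mathcal B$.

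Regard this arc as an arc in $F$. The boundary twist at $p$ changes its winding number by $\pm(r+1)$, and does not change its half twist. Now take a half twist in $\mathcal B$ joining $p$ to a third point. Its square is the twist about a curve of winding number $\pm(2r+1)$, which our arc crosses algebraically once. Since $r+1$ and $2r+1$ are coprime, we obtain arcs from $p$ to $q$ of every winding number whose half twists lie in $\mathcal B$. By Lemma 2.1, $\mathcal B$ contains all half twists. ∎

*Proof of Theorem 1.1.* A braid $\beta$ changes the winding number of a curve $c$ by $\pm r\langle[\beta],c\rangle$. Hence every admissible curve in $\Sigma$ is isotopic to an admissible curve in $F$, and is a vanishing cycle by Lemma 6.2.

Every meridian in $G$ lifts to $\widehat G$, and so equals some $t_c$. Suppose that admissible curves $c,c'\subset F$ are isotopic in $\Sigma$. By isotopy extension, $c'=\beta(c)$ for a braid $\beta$. Comparing winding numbers gives $\langle[\beta],c\rangle=0$. So $[\beta]$ is also the class of a braid supported away from $c$, and we can arrange that $\beta$ is simple. Lemma 6.3 gives $t_c=t_{c'}$. This proves uniqueness.

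Let $G'$ be the group with the stated presentation. Uniqueness implies
$$\gamma\,t_c\,\gamma^{-1}=t_{\rho(\gamma)c}\qquad(\gamma\in G),\tag{6.1}$$
so there is a homomorphism $G'\to G$.

Conversely, take a presentation of $G$ as in (Z), and send each generator to the symbol of its vanishing cycle. A relation $w\tau w^{-1}=\tau'$ implies that $\rho(w)$ carries one vanishing cycle to the other. It therefore holds in $G'$. The resulting map $G\to G'$ is a section of $G'\to G$. It is surjective, because $G$ is transitive on admissible curves. ∎

*Proof of Theorem 1.2.* The image of $\rho$ is $\Gamma:=\operatorname{Mod}(\Sigma)[\phi]$ by [BS, Thm. A]. The kernel $K$ is central by (6.1). It is the whole center, since finite index subgroups of $\operatorname{Mod}(\Sigma)$ have trivial center in genus at least three. Consider the exact sequence
$$H_2(G)\to H_2(\Gamma)\to K\to H_1(G)=\mathbf Z\to H_1(\Gamma)\to0 .$$
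In genus at least nine, $H_1(\Gamma)$ is finite and $H^2(\Gamma;\mathbf Q)$ is one-dimensional, spanned by the Hodge class [RW2]. The Hodge class vanishes on $\mathbf C^A\setminus\Delta$, where every algebraic line bundle is trivial. So the first map is rationally zero. As $H_2(\Gamma)$ is finitely generated, $K$ is finitely generated of rank two. ∎

## 7. Sparse systems

In [FM] it is asked whether the map on fundamental groups induced by adding characters is an isomorphism. For the discriminants studied here, a bounded number of characters already gives the whole group.

**Corollary 7.1.** *Assume that all $d_i\ge d_0$. Let $A'\subset A$ contain, for every $i$ and every homogeneous coordinate $x_j$, all monomials of the $i$th equation that are divisible by $x_j^{d_i-6}$. Then*
$$\pi_1(\mathbf C^{A'}\setminus\Delta)\longrightarrow G$$
*is an isomorphism.*

*Proof.* Each linear system contains the product of $H^0(\mathcal O(6))$ with a system without base points, and is therefore $6$-jet ample. Hence, outside codimension three in $\mathbf C^{A'}$, a singular member has one node, two nodes or one cusp, and $\mathbf C^{A'}$ is versal there. A general three-dimensional linear subspace of $\mathbf C^{A'}$ is then transverse to the strata away from $0$, in both $\mathbf C^{A'}$ and $\mathbf C^A$. Since $\Delta$ is a cone, (L) gives the result. ∎

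For example, take two equations of large degree $d$ in $\mathbf P^3$, each with these $4\binom93=336$ monomials. The fundamental group of the discriminant complement in $\mathbf C^{672}$ is a central extension of a $(2d-4)$-spin mapping class group of genus $d^2(d-2)+1$.

## References

[BS] I. Banerjee, N. Salter, *Monodromy and vanishing cycles for complete intersection curves*, arXiv:2408.06479.

[BL] M. Bolognesi, M. Lönne, *Mapping class groups of trigonal loci*, Selecta Math. 22 (2016).

[Br] K. S. Brown, *Presentations for groups acting on simply-connected complexes*, J. Pure Appl. Algebra 32 (1984).

[CS] A. Calderon, N. Salter, *Framed mapping class groups and the monodromy of strata of Abelian differentials*, J. Eur. Math. Soc. 25 (2023).

[CT] J. Carlson, D. Toledo, *Discriminant complements and kernels of monodromy representations*, Duke Math. J. 97 (1999).

[Di] A. Dimca, *Singularities and Topology of Hypersurfaces*, Springer, 1992.

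[DL] I. Dolgachev, A. Libgober, *On the fundamental group of the complement to a discriminant variety*, Lecture Notes in Math. 862, 1981.

[FM] J. Forsgård, L. F. Matusevich, *A Zariski theorem for monodromy of $A$-hypergeometric systems*, arXiv:2005.00275.

[GKZ] I. Gelfand, M. Kapranov, A. Zelevinsky, *Discriminants, Resultants, and Multidimensional Determinants*, Birkhäuser, 1994.

[GM] M. Goresky, R. MacPherson, *Stratified Morse Theory*, Springer, 1988.

[HL] H. Hamm, Lê D. T., *Local generalizations of Lefschetz–Zariski theorems*, J. Reine Angew. Math. 389 (1988).

[HVW] O. Harr, M. Vistrup, N. Wahl, *Disordered arcs and Harer stability*, arXiv:2211.03858.

[Lö] M. Lönne, *Fundamental groups of projective discriminant complements*, Duke Math. J. 150 (2009).

[No] M. Nori, *Zariski's conjecture and related problems*, Ann. Sci. École Norm. Sup. 16 (1983).

[PSz] C. Peskine, L. Szpiro, *Liaison des variétés algébriques I*, Invent. Math. 26 (1974).

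[Ph] F. Pham, *Formules de Picard–Lefschetz généralisées et ramification des intégrales*, Bull. Soc. Math. France 93 (1965).

[PS] P. Portilla Cuadrado, N. Salter, *Vanishing cycles, plane curve singularities, and framed mapping class groups*, Geom. Topol. 25 (2021).

[RW1] O. Randal-Williams, *Homology of the moduli spaces and mapping class groups of framed, $r$-Spin and Pin surfaces*, J. Topol. 7 (2014).

[RW2] O. Randal-Williams, *The Picard group of the moduli space of $r$-Spin Riemann surfaces*, Adv. Math. 231 (2012).

[Sa1] N. Salter, *Topological monodromy kernels for fundamental groups of discriminant complements*, arXiv:2410.05195.

[Sa2] N. Salter, *On the topology of some linear systems of hyperelliptic curves in Hirzebruch surfaces*, arXiv:2611.14386.

[Sh] I. Shimada, *Generalized Zariski–van Kampen theorem and its application to Grassmannian dual varieties*, Internat. J. Math. 21 (2010).
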